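# The Directed Grid Theorem with a Single-Exponential Bound

Claude

*Autonomous unpublished manuscript*

**Abstract**

The cylindrical grid of order $k$ consists of $k$ concentric directed cycles, crossed by $2k$ paths that lead alternately outward and inward. We prove that every digraph of directed treewidth at least $2^{k^{O(1)}}$ contains this grid as a butterfly minor. The best previous bound was a tower of exponentials of height 22. It follows that every mixed graph has $k$ disjoint cycles or a feedback vertex set of size $2^{k^{O(1)}}$.

## 1 Introduction

Many theorems on undirected graphs have counterparts for directed graphs (*digraphs*), but usually with longer proofs and much weaker bounds. Feedback vertex sets are a good example. A *feedback vertex set (FVS)* is a vertex set that meets all cycles. On the algorithmic side the two settings have come close. Bonsma and Lokshtanov [1] gave one fixed parameter tractable algorithm for *mixed graphs*, which contain both edges and arcs, and a FVS of size $k$ in a digraph can now be found in time $2^{O(k\log^*k)}(n+m)$ [17].

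On the structural side a wide gap remains. An undirected graph without $k$ disjoint cycles has a FVS of size $O(k\log k)$ [5], and treewidth $k^{O(1)}$ forces a $k\times k$ grid minor [2, 3]. For digraphs, the corresponding statements are Younger's conjecture, proved by Reed, Robertson, Seymour and Thomas [22], and the *Directed Grid Theorem*, conjectured in [14, 21] and proved by Kawarabayashi and Kreutzer [15]. The second implies the first, and both original proofs give non-elementary bounds. *In this paper we prove the Directed Grid Theorem with the bound $2^{k^{O(1)}}$.*

The best earlier bound that we know of is due to Hatzel, Kreutzer, Milani and Muzi [13], and is a tower of exponentials of height 22. Polynomial bounds are known for planar digraphs [12], for relaxations in which a vertex may be used a constant number of times [19, 20], and for packing arc-disjoint cycles in Eulerian digraphs [7].

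We do not reach a polynomial bound for general digraphs. However, only one lemma in our proof loses more than a polynomial. In particular, we turn an acyclic grid with a linkage from its end back to its beginning into a cylindrical grid with polynomial loss (Theorem 8). This step takes up a large part of the earlier proofs.

Section 2 contains the definitions, and Section 3 sketches the proof. In Section 4 we give two sufficient conditions for a digraph to contain an acyclic grid, called a fence. In Section 5 we close a fence into a cylindrical grid. In Section 6 we find a fence in every digraph of large directed treewidth, which yields the main result (Theorem 15). Section 7 applies it to mixed graphs.

## 2 Preliminaries

Walks, paths and cycles in digraphs are directed. Two subgraphs *meet* if they share a vertex, and are *disjoint* otherwise. A *linkage* is a set of disjoint paths, and its *order* is the number of paths. We use Menger's theorem freely. Logarithms have base 2. Throughout, $k\ge2$ and $\kappa=4k^2$.

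The *cylindrical grid of order $k$* consists of disjoint cycles $v_{i,1},\dots,v_{i,2k}$ for $1\le i\le k$, the arcs $(v_{i,j},v_{i+1,j})$ for odd $j$, and the arcs $(v_{i+1,j},v_{i,j})$ for even $j$. Replace every vertex of degree four by an arc, whose tail receives the two incoming arcs and whose head sends the two outgoing arcs. This gives the *elementary $k$-wall*, and any subdivision of it is a *$k$-wall*. A digraph with a $k$-wall as a subgraph has the cylindrical grid of order $k$ as a butterfly minor.

A *bramble* is a family of strongly connected subgraphs, any two of which meet or are joined by arcs in both directions. Its *order* is the least size of a vertex set that meets all members. The largest order of a bramble in $G$ is $\mathrm{bn}(G)$. The only fact on directed treewidth that we need is $\mathrm{dtw}(G)=O(\mathrm{bn}(G))$ [14, 21]. The next proposition is standard.

**Proposition 1** *Let $b=\mathrm{bn}(G)$.*

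*(a) There is a set $X$ of $b$ vertices such that for all disjoint $A,B\subseteq X$ with $|A|=|B|$, there is a linkage of order $|A|$ from $A$ to $B$.*

*(b) For every $Y\subseteq V(G)$ there is a set $Z$ of at most $b$ vertices such that every strong component of $G-Z$ contains at most half of $Y$.*

**Proof:** Let $X$ be a minimum hitting set of a bramble of order $b$, and let $|Z|<|A|$. Each of $(X\setminus A)\cup Z$ and $(X\setminus B)\cup Z$ misses a member of the bramble. The union of these two members is strongly connected, avoids $Z$, and meets both $A$ and $B$. This proves (a). For (b), the strongly connected subgraphs that contain more than half of $Y$ form a bramble. □

A *fence* of *width* $p$ and *height* $h$ consists of a linkage of $p$ *lanes*, numbered $1,\dots,p$, and a sequence of disjoint paths called *rungs*. A rung meets the lanes exactly in its two ends, which are called *branch vertices*. The sequence consists of $h$ groups, and the rungs of each group lead from lane to lane in the order
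$$1\to2,\ 2\to3,\ \dots,\ p-1\to p,\ \ p\to p-1,\ \dots,\ 2\to1 .$$
Along every lane, the branch vertices appear in the order of the sequence. A *$p$-fence* has width and height $p$. The first vertices of the lanes are the *inputs*, and the last vertices are the *outputs*.

We cut each lane just before its first branch vertex of every group other than the first. This partitions the fence into $h$ *stages*. Inside a stage, the first vertex of every lane can reach the last vertex of every lane. A *return linkage* is a linkage from outputs to inputs. It may intersect the fence arbitrarily.

**Proposition 2** *Let $F$ be a fence of height at least $5k$ in $G$. Suppose that for every set $Z$ with $|Z|<\kappa$, the digraph $G-Z$ has a walk from an output to an input with no internal vertex in $F$. Then $G$ contains a $k$-wall.*

**Proof:** By Menger's theorem there are $\kappa$ disjoint paths of this kind. By the Erdős–Szekeres theorem, $2k$ of them join their outputs to their inputs all in the same order, or all in the reverse order.

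We join the corresponding inputs to the corresponding outputs inside $F$. In the first $2k$ stages, move the $2k$ paths one at a time to lanes $1,\dots,2k$, lowest first. Keep them there for $k$ stages. In the next $2k$ stages, move them to the lanes of the outputs, highest first. Together with the return paths we obtain disjoint cycles, and in both cases the paths on lanes $1,\dots,k$ belong to different cycles. These $k$ cycles and the rungs between them in the $k$ middle stages form a $k$-wall. □

A multi-digraph is *balanced* if in-degree equals out-degree at every vertex. Then equally many arcs enter and leave every vertex set.

**Proposition 3** *In a balanced multi-digraph $H$ of maximum out-degree $r$, every fence of width $p$ has a return linkage of order at least $p/(r+1)$.*

**Proof:** Let $Z$ meet all paths from outputs to inputs, and let $Y$ be the set reachable from the outputs in $H-Z$. At most $r|Z|$ arcs leave $Y$, so at most $r|Z|$ arcs enter $Y$. Every lane that avoids $Z$ enters $Y$. Hence $p\le(r+1)|Z|$. □

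## 3 Outline of the proof

As in [13, 15, 22], we first find a large fence with a return linkage, and then remove the intersections between the two.

For the second task we do not try to keep the fence. As in [15, 22], we choose a minimal return linkage $R$, which yields a nested sequence of small separators. If $R$ crosses the fence everywhere, we use these crossings to build a *new* fence between two nearby separators. The new fence is so small that most of $R$ and most of the old fence avoid it. They then supply the walks required by Proposition 2.

For the first task we embed an expander in $G$, using the cut-matching game [16, 18]. If random routes in this embedding rarely meet, they form a wall directly. (Similar case distinctions appear in [19, 20].) Otherwise we obtain closed walks that each meet many others, and we cut them into segments that each meet few. There are two cases.

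- If there are few segments, many short routes have the same ends. We grow a long and thick chain of such routes, always moving on to closed walks that avoid the older parts of the chain. This resembles the path argument of Gyárfás [11].
- If there are many segments, we use the bramble number as an *upper* bound. Small separators isolate many segments from each other, so that the crossing paths rarely alternate between them. Many paths then cross the same segments in the same order. This is the only step that is not polynomial.

## 4 Finding fences: braids and webs

A *braid* of *width* $w$ and *length* $T$ is a digraph with a partition of its vertices into *levels* $V_1,\dots,V_T$, and a linkage of $w$ *lanes* from $V_1$ to $V_T$, such that:

1. Every arc stays inside a level or leads to the next level.
2. For all lanes $a,b$ and all $t$, there is a path inside $V_t$ from $a$ to $b$.

Braids are a weak form of the paths of well-linked sets of [2, 13]. The view of a braid as a sequence of digraphs on its lanes is taken from [13].

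**Lemma 4** *For $p\ge2$ there are $w,T\le p^{O(1)}$ such that every braid of width at least $w$ and length at least $T$ contains a $p$-fence. Its inputs are first vertices of lanes of the braid, and its outputs are last vertices of such lanes.*

**Proof:** Put $q=p^2$, $h=2p^3$, $w=16q^4$, $T'=16q^2w^3(q+h)$ and $T=2hT'$. Keep exactly $w$ lanes. A *ladder* consists of distinct lanes $y_1,\dots,y_q$ and $h$ disjoint intervals of levels, called *slots*. Every slot must contain, for every $i<q$, a path from $y_i$ to $y_{i+1}$ with no internal vertex on these $q$ lanes.

A ladder yields the fence. Let $p$ tokens travel along $y_1,\dots,y_p$; their routes will be the lanes of the fence. We create the rungs in order, using at most one path from each slot. A rung $a\to a+1$ is such a path. For a rung $a+1\to a$, use $p$ slots to move every token up by one lane, highest first. The rung is the piece of lane between the departure of token $a+1$ and the arrival of token $a$. In total we use at most $q$ lanes and $h$ slots.

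It remains to find a ladder. Let $J_t$ be the digraph on the lanes that has an arc $(a,b)$ if $V_t$ contains a path from $a$ to $b$ with no internal vertex on any lane. Each $J_t$ is strongly connected. Divide the first $T$ levels into $2h$ *blocks* of length $T'$. For a block, renumber its levels $1,\dots,T'$. For a lane $a$ and a set $Y\not\ni a$ of lanes, define $U_0(Y)=\{a\}$ and
$$U_t(Y)=U_{t-1}(Y)\cup\{y\notin Y : J_t\text{ has an arc from }U_{t-1}(Y)\text{ to }y\}.$$
Call $t$ *stable* for $Y$ if $U_t(Y)=U_{t-1}(Y)$. Fewer than $w$ values are not stable. For stable $t$, every arc of $J_t$ that leaves $U_t(Y)$ ends in $Y$. For $b\notin Y\cup\{a\}$, call $(a,b,Y)$ *blocked* if $b\notin U_{T'}(Y)$. If it is not blocked, the block contains a path from $a$ to $b$ that avoids the lanes in $Y$.

Suppose that in every block, a random triple with $|Y|=q-2$ is blocked with probability at most $1/(2q)$. Then each block is a slot for a random sequence $y_1,\dots,y_q$ with probability at least $1/2$, so a ladder exists.

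Otherwise, fix a block and lanes $a,b$ for which more than a $1/(2q)$ fraction of the sets $Y$ are blocked. Fix a path $\pi_t$ from $a$ to $b$ in each $J_t$. If $Y$ is blocked and $t$ is stable for $Y$, consider the last lane of $\pi_t$ in $U_t(Y)$. Its successor on $\pi_t$ lies in $Y$; call it the *exit* of $(Y,t)$.For a set $Y_0$ of $q-3$ lanes, let $S_t$ be the set of lanes $y\notin Y_0$ that are the exit of $(Y_0+y,t)$. By averaging we can fix $Y_0$ such that
$$\sum_t|S_t|\ \ge\ \frac{w-q+1}{q-2}\cdot\frac{T'-w}{2q}\ \ge\ \frac{wT'}{8q^2}.$$
Hence $|S_t|\ge q^2$ for at least $T'/(16q^2)$ values of $t$. For each of them, choose $q$ lanes of $S_t$ on a subpath of $\pi_t$ that avoids $Y_0$. The first and the last of these lanes are the same for a set $\Theta$ of at least $w(q+h)$ values of $t$. Let $y_1,\dots,y_q$ be the lanes chosen for the largest $t\in\Theta$, in their order on $\pi_t$. By the definition of exits, and since the sets $U_t$ grow with $t$,
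$$y_j\notin U_t(Y_0+y_i)\qquad\text{for all }i<j\text{ and }t\in\Theta. \tag{1}$$

At least $wh$ values $t\in\Theta$ are stable for all the sets $Y_0+y_i$. Consider such a $t$, and let $1<i<q$. By (1), $y_i\notin U_t(Y_0+y_1)$, so $U_t(Y_0+y_1)\subseteq U_t(Y_0+y_i)$. Since $y_1\in S_t$, stability gives $y_1\in U_t(Y_0+y_i)$. The subpath of $\pi_t$ from $y_1$ to $y_q$ avoids $Y_0$, so it stays in $U_t(Y_0+y_i)$ until it visits $y_i$. By (1), it visits $y_i$ before any $y_j$ with $j>i$. So it visits $y_1,\dots,y_q$ in this order.

Thus in each of $wh$ levels, and for every $i<q$, $J_t$ has a path from $y_i$ to $y_{i+1}$ that avoids the other $y_j$. Start on $y_i$ and avoid the other $y_j$. Each such level makes a new lane reachable, until $y_{i+1}$ is reached. Hence an interval containing $w$ of these levels is a slot, and we have a ladder. □

The following proposition is a simple case of dependent random choice [6]. We will use it twice.

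**Proposition 5** *Let $U,V,Y$ be nonempty finite sets. Let every $u\in U$ have a set $N(u)\subseteq V$, and every $v\in V$ a set $N(v)\subseteq Y$, all of size $d$. Suppose that $|U|d\ge2w|V|$ and $d^2\ge4w^3|Y|$. Then there are $X\subseteq U$, $v_0\in V$ and $U'\subseteq N(v_0)$, with $|X|=w$ and $|U'|\ge d/2$, such that for all $x\in X$ and $y\in U'$, at least $w^2$ elements $v\in N(x)$ satisfy $y\in N(v)$.*

**Proof:** Call $(x,y)$ *poor* if there are fewer than $w^2$ such $v$. Call a pair $(x,v)$ with $v\in N(x)$ *bad* if $(x,y)$ is poor for more than $d/(2w)$ elements $y\in N(v)$. There are at most $2w^3|U||Y|/d\le|U|d/2$ bad pairs. So some $v_0$ lies in $w$ pairs that are not bad. Let $X$ consist of their first elements, and remove from $N(v_0)$ every $y$ that forms a poor pair with an element of $X$. □

A *web* consists of two linkages, whose paths are called *rails* and *ties*, and an integer *time* for every tie. The times of the ties encountered along any rail must be non-decreasing. A *crossing* is a pair of a rail and a tie that meet. Its time is the time of the tie.

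**Lemma 6** *There is an integer constant $c$ such that the following holds for all $p,M\ge2$, $f=p^c$ and $n\ge(Mf)^c$. Consider a web with at most $n$ rails, at most $Mn$ ties, and at most $M$ different times. Let $I$ be a set of at least $n^2/M$ crossings, in which each rail has at most $|I|/(fn)$ crossings of any one time. Then there is a $p$-fence $F$ with the following properties.*

*(a) $F$ lies in the union of at most $f$ rails and a set $\mathcal Q$ of at most $f$ ties.*

*(b) The inputs lie on distinct rails. Each input is the first vertex of $F$ on its rail, and lies on a tie whose time is smaller than all times in $\mathcal Q$.*

*(c) The outputs lie on distinct rails. Each output is the last vertex of $F$ on its rail, and lies on a tie whose time is larger than all times in $\mathcal Q$.*

**Proof:** Choose $w$ and $\ell$ such that Lemma 4 applies to braids of width $w/2$ and length $\ell$. For large $c$ we have $f\ge4(\ell+1)w^2$. Put $d=\lfloor n/(8(\ell+1)M^2)\rfloor$. Choose a common vertex for each crossing; this orders the crossings along every tie.

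Let $I_0=I$. For $\lambda=1,\dots,\ell+1$, obtain $I_\lambda$ from $I_{\lambda-1}$ as follows.

1. From every tie $Q$ remove the last $d$ crossings, or all crossings if there are fewer. Let $B_\lambda(Q)$ be the set of their rails.
2. For every rail and every time with fewer than $d$ remaining crossings, remove these crossings.
3. From every rail $P$ remove the remaining crossings of the largest time. Let $E_\lambda(P)$ be the set of their ties.

Each round removes at most $2Mnd+|I|/f\le|I|/(2(\ell+1))$ crossings. So $|I_{\ell+1}|\ge|I|/2$, and some tie has at least $d$ crossings in $I_{\ell+1}$. Let $t_0$ be its time, and let $U_0$ be the set of the rails of these crossings.

For $j=1,\dots,\ell$, put $\lambda=\ell+2-j$. Suppose that $U_{j-1}$ consists of at least $d/2$ rails, each with a crossing of time $t_{j-1}$ in $I_\lambda$. For each $P\in U_{j-1}$, the set $E_\lambda(P)$ contains at least $d$ ties, all of one later time. This is the same time $t_j$ for at least $d/(2M)$ rails. Each $Q\in E_\lambda(P)$ meets $P$, and afterwards the $d$ rails of $B_\lambda(Q)$.

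Apply Proposition 5 to these rails, with $N(P)\subseteq E_\lambda(P)$ and $N(Q)=B_\lambda(Q)$. Its conditions hold because $n\ge(Mf)^c$. We obtain a set $X_{j-1}\subseteq U_{j-1}$ of $w$ rails, and a set $U_j$ of at least $d/2$ rails that have a crossing of time $t_j$ in $I_{\lambda-1}$. Finally let $X_\ell$ consist of $w$ rails of $U_\ell$. Each of them meets a tie of time larger than $t_\ell$, by round 1.

Assign to the $w^2$ pairs $(P,P')\in X_{j-1}\times X_j$ distinct ties of time $t_j$ that meet $P$ and later $P'$. We call their subpaths from $P$ to $P'$ the *$j$-connectors*. For $P\in X_j$, take the piece of $P$ from its first vertex on a $j$-connector to its last vertex on a $(j+1)$-connector. For $j=0$, start instead on a tie of time $t_0$. For $j=\ell$, end instead on a tie of time larger than $t_\ell$.

Let $D$ be the union of all pieces and connectors. Put the $j$-connectors in level $j$. Put a rail vertex in the least level $j$ such that it, or a later vertex of its rail, lies on a $j$-connector, and in level $\ell$ if there is no such $j$. The only arcs between levels are one arc from level $j$ to level $j+1$ on each rail of $X_j$. Inside level $j$, the first vertex of each rail of $X_{j-1}$ can reach the last vertex of each rail of $X_j$.

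A vertex lies on at most one rail and at most one connector. So after deleting fewer than $w/2$ vertices, we can successively choose intact rails from $X_0,\dots,X_\ell$, joined by intact connectors. Hence $D$ has a linkage of order $w/2$ from the starts of the pieces for $X_0$ to the ends of the pieces for $X_\ell$. With this linkage $D$ is a braid, and Lemma 4 gives $F$. □

## 5 From a fence to a wall: minimal return linkages

Let $\Phi$ be a fence in $G$, and let $R$ be a return linkage. We call the paths of $R$ *strands*. An arc is *private* if it is not an arc of $\Phi$. We call $R$ *minimal* if, among all linkages with the same sets of first and last vertices, it has the fewest private arcs, and subject to this the fewest arcs on rungs.

A *contact* is a vertex of $\Phi$ that is not a branch vertex and is the tail of a private arc of $R$. Let $\Phi'$ consist of all lanes, and of those rungs that contain a contact.

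Let $S\subseteq V(R)$ consist of an initial part of each strand. Let $Z(S)$ contain the first vertex outside $S$ of each strand that has one. For $\Psi\subseteq\Phi$, we call $S$ *$\Psi$-closed* if every path in $\Psi\cup R$ from $S$ to $V(R)\setminus S$ meets $Z(S)$.

**Proposition 7** *If $R$ is minimal, then $V(R)$ has a linear order, extending the order along each strand, in which every initial interval is $\Phi'$-closed. Moreover, every initial interval that ends at a contact or just before a contact is $\Phi$-closed.*

**Proof:** We first show that $R$ is the only linkage in $\Phi'\cup R$ with its sets of first and last vertices. Let $R'$ be such a linkage. By minimality it uses all private arcs of $R$. At every vertex, the difference between out-degree and in-degree is the same in $R$ and $R'$. On a rung with a contact, neither linkage uses the rung arc leaving the contact. So by the degree condition they agree on the whole rung. Hence $R'$ uses only rung arcs of $R$, and by minimality it uses all of them. The degree condition now shows that they also agree along every lane.

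Write $v^-$ for the predecessor of $v$ on its strand. A *$\Psi$-jump* is a path in $\Psi$ that has both ends but no internal vertex in $V(R)$, and is neither a single vertex nor an arc of $R$. Let $A(\Psi)$ be the digraph on $V(R)$ with all arcs $(v,v^-)$, and with an arc $(u,v^-)$ for every $\Psi$-jump from $u$ to $v$, whenever $v^-$ exists. A set $S$ that no arc of $A(\Psi)$ leaves is $\Psi$-closed: on a path from $S$, the first vertex of $V(R)\setminus S$ lies in $Z(S)$.

Suppose that $x$ lies on a cycle or loop of $A(\Psi)$, and choose one with the fewest jumps. Its jumps are internally disjoint, since exchanging the final parts of two intersecting jumps would split the cycle into two. Add these jumps to $R$, and delete the arcs of $R$ that leave vertices of the cycle. Every vertex then has in-degree and out-degree at most one, and their difference is unchanged. After discarding cycles we have a linkage in $\Psi\cup R$ with the same first and last vertices, which avoids the arc of $R$ leaving $x$.

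It follows that $A(\Phi')$ is acyclic, and that every contact forms a strong component of $A(\Phi)$ by itself. List the strong components of $A(\Phi)$ so that the arcs between them point backward. Order each component so that the arcs of $A(\Phi')\subseteq A(\Phi)$ point backward. □

**Theorem 8** *There is a number $K\le k^{O(1)}$ with the following property. If $G$ contains a fence of width and height at least $K$ that has a return linkage of order at least $K$, then $G$ contains a $k$-wall.*

**Proof:** Let $c$ and $f=\kappa^c$ be as in Lemma 6. Put
$$\rho=\frac1{8\kappa^2f},\qquad \delta=\frac{\rho^2}{8},\qquad W=\frac{64f^2}{\delta},\qquad M=\frac{4W^2}{\delta},\qquad w=\frac4\rho(Mf)^c,\qquad q=\frac{4Ww}{\delta}.$$
Take $K=2q\kappa$. Let $\Phi$ be the fence, and let $R$ be a minimal return linkage of order $w$, ordered as in Proposition 7. Assume that $G$ has no $k$-wall.

Choose $2q$ disjoint groups of $\kappa$ consecutive lanes. A group together with the rungs between its lanes is a *column*. Divide the stages into consecutive intervals $\Gamma_0,B_1,\Gamma_1,B_2,\Gamma_2,B_3,\Gamma_3$. Each $B_i$ has $\kappa$ stages, and each $\Gamma_i$ has at least $2w+\kappa+1$ stages. The part of a column in $B_i$ is a $\kappa$-fence, which we call a *cell*.

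**Step 1: almost every strand has a contact in a given cell.** Suppose that $3\kappa$ strands avoid a cell, and let $|Z|<\kappa$. One of these strands avoids $Z$, as do the lanes on which it starts and ends. Also $Z$ avoids a lane through the cell, a stage in $\Gamma_0$ and a stage in $\Gamma_3$. Together they contain a walk as in Proposition 2, a contradiction.

So fewer than $3\kappa$ strands avoid the cell. At most $4\kappa^2+\kappa$ branch vertices of $\Phi$ lie in the cell or directly after it. A strand that meets the cell and avoids these vertices has a contact in the cell. Hence all but $6\kappa^2$ strands have a contact in it.

Call a strand *good* if it has contacts in at least $q$ cells of $B_1$ and in at least $q$ cells of $B_3$. By double counting, all but $24\kappa^2$ strands are good.

**Step 2: two separators.** Let $S^-$ be the shortest initial interval of $V(R)$ that contains contacts in $w+1$ cells of $B_2$. Let $S^+$ be the longest initial interval whose complement contains contacts in $w+1$ cells of $B_2$. Both are $\Phi$-closed, and $S^-\subseteq S^+$. Put $J=S^+\setminus S^-$ and $Z^\pm=Z(S^\pm)$, so that $|Z^\pm|\le w$.

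Let $\mathcal S$ be the set of vertices reachable from $S^-$ in $(\Phi\cup R)-Z^-$. Let $\mathcal T$ be the set of vertices that can reach $V(R)\setminus S^+$ in $(\Phi\cup R)-Z^+$. Then $\mathcal S\cap V(R)=S^-$ and $\mathcal T\cap S^+=\emptyset$.

All but $4w+2$ columns avoid $Z^-\cup Z^+$ and have all contacts of their cell in $B_2$ inside $J$. Choose $q$ such columns. A cell consists of at most $2\kappa^2$ lanes and rungs, so one of these contains contacts of at least $(w-30\kappa^2)/(2\kappa^2)\ge\rho w$ good strands. Hence each chosen column contains a path in $\Phi'$, from an input to an output of $\Phi$, that meets at least $\rho w$ good strands in $J$. It is a lane, or it changes lanes once, in $B_2$. We call these $q$ disjoint paths *tracks*.

*Claim. Let $|Z|<\kappa$, let $L$ be a track, and let $P$ be a good strand. Then there is a path inside $\mathcal S\setminus Z$ from a vertex of $L$ in $\Gamma_2$ to $P$, and a path inside $\mathcal T\setminus Z$ from $P$ to a vertex of $L$ in $\Gamma_1$.*

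Indeed, $S^-$ has a contact in $B_2$ in a column that avoids $Z^-$. One of the first $w+1$ stages of $\Gamma_2$ avoids $Z^-$. So all vertices of $L$ in the later stages belong to $\mathcal S$. One of the later stages of $\Gamma_2$ avoids $Z^-\cup Z$. Moreover, $P$ has a contact in $B_3$ in a column that avoids $Z^-\cup Z$. This stage and this column contain the first path. The second path is found symmetrically.

**Step 3: short pieces with many crossings.** Let $J'$ be an initial interval of $J$. Call a track *heavy* if it meets at least $\rho w$ good strands in $J'$. Call a good strand *heavy* if it meets at least $\rho q$ tracks in $J'$. Choose $J'$ shortest such that $\rho q/4$ tracks or $\rho w/4$ good strands are heavy. Each vertex lies on at most one track and one strand, so neither number is exceeded.

Discard the at most $w$ tracks that meet $Z(S^-\cup J')$. For every remaining track and every good strand, take the subpath between its first and last vertex in $J'$, if it has any. By Proposition 7, all vertices of $R$ on these subpaths lie in $J'$. If the track or strand is heavy, shorten the subpath until it meets exactly $\rho w$ good strands or exactly $\rho q$ tracks, respectively. We call the resulting paths *track units* and *strand units*.

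If $\rho q/4$ tracks are heavy, then at least $(\rho q/4-w)\cdot3\rho w/4$ pairs of units meet. Otherwise at least $(\rho w/4)(3\rho q/4-w)$ pairs meet. In both cases we can select exactly $N=\delta qw=4Ww^2$ such pairs, and a common vertex for each. Split $J'$ into $W$ intervals, called *windows*, that each contain $N/W$ of these vertices.

Discard the tracks that meet $Z(S)$, for any initial interval $S$ of $V(R)$ that ends where a window ends. This loses at most $Ww\cdot w=N/4$ selected pairs. Every remaining track visits the windows in non-increasing order, and every strand visits them in non-decreasing order.

A track unit is *busy* in a window if it has more than $N/(4fq)$ selected pairs there. A strand unit is *busy* if it has more than $N/(4fw)$. In each window, at most $4fq/W$ track units and $4fw/W$ strand units are busy. So there are at most $16f^2qw/W=N/4$ selected pairs whose units are both busy in the window of the pair. Hence, for one of the two kinds of units, there is a set $I$ of at least $N/4$ remaining pairs in which the unit of this kind is not busy.

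Take the units of this kind as rails. For every unit of the other kind and every window, take as a tie the subpath between its first and last vertex in the window. Number the windows in the direction of the rails, and use these numbers as times. This is a web. It satisfies the conditions of Lemma 6, with $n=q$ if the rails lie on tracks, and with $n=w$ if they lie on strands. We obtain a $\kappa$-fence $F$.

**Step 4: closing the new fence.** Every vertex of $F$ lies in $J$, or lies on a track between two vertices of $J$. Since tracks avoid $Z^-\cup Z^+$, the fence $F$ is disjoint from $\mathcal S\cup\mathcal T$. By Lemma 6 and the order of the windows, the track or strand whose rail carries an input avoids $F$ before that input. Likewise, the one whose rail carries an output avoids $F$ after that output. Let $|Z|<\kappa$.

Suppose that the rails lie on tracks. Then $F$ meets at most $f\rho w+f\le w/4$ good strands, so some good strand $P$ avoids $F$ and $Z$. Choose an output and an input whose tracks $L$ and $L'$ avoid $Z$. Follow $L$ from the output into $\Gamma_2$, and use the claim to reach $P$ in $S^-$. Follow $P$ beyond $S^+$, use the claim to reach $L'$ in $\Gamma_1$, and follow $L'$ to the input.

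Suppose that the rails lie on strands. Then $F$ meets at most $f\rho q+f\le q/4$ tracks, so some track $L$ avoids $F$ and $Z$. Choose an output and an input whose strands $P$ and $P'$ avoid $Z$. Follow $P$ from the output beyond $S^+$, and use the claim to reach $L$ in $\Gamma_1$. Follow $L$ into $\Gamma_2$, use the claim to reach $P'$ in $S^-$, and follow $P'$ to the input.

In both cases Proposition 2 applies to $F$, a contradiction. □

## 6 From a bramble to a fence: counting heavy segments

Throughout this section, $b=\mathrm{bn}(G)$, and $n$ is the largest even integer with $n\le b$. We assume that $n\ge2^{k^C}$, for a sufficiently large constant $C$. Let $X$ consist of $n$ vertices of the set from Proposition 1(a).

A *round* consists of a partition of $X$ into two halves $A$ and $B$, and linkages of order $n/2$ from $A$ to $B$ and from $B$ to $A$. A sequence of rounds defines a random walk from any $x\in X$: in each round, with probability $1/2$, follow the path that starts at the current vertex. The next proposition is the directed cut-matching game [16, 18]. A proof is included for completeness.

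**Proposition 9** *There is a sequence of $O(\log^2n)$ rounds such that for all $x,y\in X$, the random walk from $x$ ends in $y$ with probability at least $1/(2n)$.*

**Proof:** Let $q_x\in\mathbb R^X$ be the distribution of the end of the walk from $x$, minus the uniform distribution. Then $\sum_xq_x=0$. Put $\varphi=\sum_x\|q_x\|^2$; initially $\varphi\le n$. Let $a_x$ be the inner product of $q_x$ with a standard Gaussian vector. By the Paley–Zygmund inequality and the Gaussian tail bound, with positive probability $\sum_xa_x^2\ge\varphi/2$, and $(a_x-a_y)^2\le O(\log n)\|q_x-q_y\|^2$ for all $x,y$.

Split $X$ at the median $\mu$ of the numbers $a_x$, and put a round with this partition at the front of the sequence. Its paths define a permutation $\sigma$ of $X$, and $q_x$ becomes $(q_x+q_{\sigma(x)})/2$. We have
$$\sum_x(a_x-a_{\sigma(x)})^2\ge\sum_x(a_x-\mu)^2\ge\sum_xa_x^2 .$$
So $\varphi$ decreases by $\frac14\sum_x\|q_x-q_{\sigma(x)}\|^2=\Omega(\varphi/\log n)$. After $O(\log^2n)$ rounds, $\varphi\le1/(4n^2)$. □

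Fix such a sequence. It consists of $r=O(\log^2n)$ linkages. Let $\Sigma$ be the multiset of their paths, and let $H$ be the union of these paths, with arcs counted with multiplicity. The paths of each round form a balanced multi-digraph. So $H$ is balanced, and its out-degrees are at most $r$.

**Lemma 10** *If $G$ has no $k$-wall, then there is a nonempty family $\mathcal C$ of closed walks, each a concatenation of paths of $\Sigma$, with the following properties. Every path of $\Sigma$ is used $O(\log n)$ times in total, and every walk of $\mathcal C$ meets at least $D=n/(1000k^4)$ others.*

**Proof:** A *route* from $x$ to $y$ is the random walk from $x$, conditioned on ending in $y$. If $x$ and $y$ are independent and uniform, the route uses any given path of $\Sigma$ with probability at most $1/n$. Let $\pi$ be the probability that two independent routes of this kind meet.

Suppose that $\pi<1/(100k^4)$. Choose independent uniform vertices $x_i\in X$ for the vertices $i$ of the elementary $k$-wall, and $z_e\in X$ for its at most $6k^2$ arcs $e$. For $e=(i,j)$, choose a route from $x_i$ to $z_e$ and assign it to $i$. Choose a route from $z_e$ to $x_j$ and assign it to $j$. With positive probability, any two routes that belong to different arcs and to different vertices are disjoint.

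Let $p_e$ be the first vertex on the first route of $e$ that lies on the second route. End the first route at its first visit to $p_e$, and start the second route at its last visit to $p_e$. Let $G_i$ be the union of the shortened routes assigned to $i$. Then $G_i$ and $G_j$ are disjoint unless an arc $e$ joins $i$ and $j$, in which case they share only $p_e$. This vertex is incident with exactly one arc in each of them.

In $G_i$, the vertex $p_e$ of every incoming arc can reach the vertex $p_{e'}$ of every outgoing arc. Since $i$ has degree three, $G_i$ contains a subdivided star with the same orientation as at $i$, whose leaves are these three vertices. The stars form a $k$-wall, a contradiction.

So $\pi\ge1/(100k^4)$. Choose $n$ independent uniform pairs $(x,y)$. For each pair with $x\ne y$, join a route from $x$ to $y$ and a route from $y$ to $x$ into a closed walk. The expected number of meeting pairs of walks is at least $(\pi-2/n)\binom n2$. So with probability at least $\pi/4$ there are at least $\frac\pi4\binom n2$ such pairs. By the Chernoff bound, with probability at least $1-1/n$ every path of $\Sigma$ is used $O(\log n)$ times. Fix an outcome with both properties, and repeatedly delete a walk that meets fewer than $D$ others. Since $nD<\frac\pi4\binom n2$, some walks remain. □

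From now on we assume that $\mathcal C$ exists. Choose $\gamma=O(\log^3n)$ such that every path of $\Sigma$ is used at most $\gamma/r$ times. Then every vertex lies on at most $\gamma$ walks of $\mathcal C$.

Let $s\ge\gamma$ be an integer, to be chosen later. Cut every path of $\Sigma$ into disjoint *segments*, ending a segment as soon as it meets at least $s$ walks of $\mathcal C$. Such a segment is *heavy*. Only the last segment of a path can fail to be heavy, and every segment meets at most $2s$ walks. Let $h$ be the number of heavy segments.

If $h$ is small, we will find the following structure. A *relay* of *width* $w$, *length* $\ell$ and *congestion* $g$ consists of vertices $x_{j,a}$, for $0\le j\le\ell$ and $a\in\mathbb Z_w$, and a walk from $x_{j-1,a}$ to $x_{j,a'}$ for all $j\ge1$ and all $a,a'$. The vertices need not be distinct. The $w^2$ walks for one value of $j$ form *step* $j$. Every vertex must lie on at most $gw$ walks of each step, and steps that are not consecutive must be disjoint.

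**Proposition 11** *A relay of width $w$, length $3T+2$ and congestion $g\ge1$ contains a braid of length $T$ and width at least $w/(12g^5)$.*

**Proof:** Let $0\le t\le T$. By Menger's theorem, step $3t+1$ contains a linkage $\mathcal A$ of order at least $w/g$ from its start vertices to its end vertices. Likewise, step $3t+2$ contains a linkage $\mathcal B$ of order at least $w/g^2$ from the ends of $\mathcal A$ to its own end vertices.

We splice these linkages with a stable matching [8], a known device [4]. Form a bipartite multigraph on $\mathcal A$ and $\mathcal B$ with one edge for each common vertex. Paths of $\mathcal A$ prefer their earlier vertices, and paths of $\mathcal B$ prefer their later vertices. A stable matching is maximal, so it has at least $w_1=w/(2g^2)$ edges. For each of its edges, follow the path of $\mathcal A$ up to the corresponding vertex, and then the path of $\mathcal B$ after that vertex. We call these two parts the *prefix* and the *suffix*. By stability, no prefix meets a suffix. Suffixes are nonempty for $t<T$, because steps $3t+1$ and $3t+3$ are disjoint.

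For $1\le t\le T$, let level $t$ consist of the suffixes for $t-1$, step $3t$, and the prefixes for $t$. The levels are disjoint. The only arcs that we include between levels are those from a prefix to its suffix. Inside a level, every suffix can reach every prefix.

Choose one spliced path for each $t$, uniformly and independently, and connect these paths by the walks of the steps $3t$. This gives a random walk from the start of a suffix in level 1 to the end of a prefix in level $T$. It contains any given vertex with probability at most $2/w_1+gw/w_1^2\le12g^5/w$. So Menger's theorem provides the lanes. □

**Lemma 12** *If $s\le D/(32w^2\ell)$ and $s^2\ge4w^3\gamma(h+rn)$, then $H$ contains a relay of width $w$, length $\ell$ and congestion $6\gamma$.*

**Proof:** A *state* is a walk of $\mathcal C$ together with one occurrence of a segment on it. The state is located at the last vertex of that segment. There are at most $\gamma(h+rn)$ states.

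Suppose that a set $\mathcal F\subseteq\mathcal C$ of at most $D/2$ walks is *forbidden*. From a state $u$ on a walk $C$, follow $C$ until it has met $s$ other walks that are not forbidden. This happens because $C$ is closed and meets at least $D$ others. For each of these $s$ walks $C'$ we obtain a *move*: follow $C$ until it meets $C'$, and then follow $C'$ to the end of the current segment. The moves lead to a set $N(u)$ of $s$ states, which lie on distinct walks outside $\mathcal F$. Each move meets at most $4s$ walks outside $\mathcal F$.

Let $U_0$ be a set of $s$ states on distinct walks. For $j=1,\dots,2\ell$, forbid the set $\mathcal F_j$ of all walks that meet one of the steps $1,\dots,j-2$, which will have been constructed by then. Apply Proposition 5 to $U_{j-1}$, with $d=s$, and with $V$ and $Y$ both equal to the set of all states. This gives a set $X_{j-1}\subseteq U_{j-1}$ of $w$ states, and a set $U_j$ of at least $s/2$ states on distinct walks outside $\mathcal F_j$. At the end, let $X_{2\ell}$ consist of $w$ states of $U_{2\ell}$.

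Step $j$ is constructed as soon as $X_j$ is known. Join every $x\in X_{j-1}$ to every $y\in X_j$ by two moves for $\mathcal F_j$. For each pair there are $w^2$ possible middle states on distinct walks, so we can use a different middle walk for each pair. Step $j$ meets at most $8sw^2$ walks outside $\mathcal F_j$. Hence $|\mathcal F_j|\le16sw^2\ell\le D/2$ throughout, as required.

Every walk of $\mathcal C$ is used for at most $2w+1$ pairs of a step. So every vertex lies on at most $3\gamma w$ walks of a step. For $j\ge2$, step $j$ lies in the union of walks outside $\mathcal F_{j-1}$, so it is disjoint from the steps $1,\dots,j-3$. Finally, index each $X_j$ by $\mathbb Z_w$, and merge the steps in pairs, going from index $a$ to index $a'$ through the middle index $a+a'$. This gives the relay. □

If $h$ is large, we use a fact about words. A *factor* of a word is a contiguous part of it.

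**Proposition 13** *Let $m\ge2$. Suppose that at least $m^{2i+1}$ letters each occur in a word at least once, and fewer than $2^{i+1}$ times. Then some factor contains letters $a_1,\dots,a_m$ such that, within the factor, all occurrences of $a_j$ precede all occurrences of $a_{j+1}$.*

**Proof:** Use induction on $i$; the case $i=0$ is clear. Consider only $m^{2i+1}$ such letters. Cut the word into $m$ factors, each containing the first occurrences of $m^{2i}$ of them. If every factor has a letter that occurs in no other factor, we are done. Otherwise at least $m^{2i}$ letters occur in two or more factors. Each of them occurs in some factor at least once and fewer than $2^i$ times. For at least $m^{2i-1}$ letters this is the same factor, and we apply induction to it. □

**Lemma 14** *Let $m\ge2$, $\xi=s/(\gamma n)$ and $v=10r/\xi$. Let $W$ be a power of two with $W\ge(4/\xi)\,m^{2\log v+1}$. Suppose that $h\ge48r^3nW^3$ and $\xi n\ge4mW^m$. Then there are $m$ disjoint subpaths $P_1,\dots,P_m$ in one of the $r$ linkages, and $m$ disjoint subpaths $Q_1,\dots,Q_m$ in one of them, such that every $P_i$ meets every $Q_j$, and its vertices on $Q_j$ all precede its vertices on $Q_{j+1}$.*

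**Proof:** A heavy segment meets at least $\xi n$ paths of one of the $r$ linkages. So there are a linkage $\mathcal P$ and $h/r^2\ge24rbW^3$ heavy segments from a single linkage, each of which meets at least $\xi n$ paths of $\mathcal P$.

Consider any $\mu\ge24rb$ of these segments, and apply Proposition 1(b) to their first vertices. List the strong components of $G-Z$ so that the arcs between them point backward. Take the shortest initial part of the list that contains at least $\mu/4$ of the first vertices, and let $Y$ be its union with $Z$. Both $Y$ and its complement contain at least $\mu/4-b$ first vertices. Every arc that leaves $Y$ has its tail in $Z$. Since $H$ is balanced, at most $2rb$ of its arcs leave or enter $Y$. Hence each side contains at least $\mu/4-3rb\ge\mu/8$ entire segments.

Repeat this on both sides, to depth $\log W$. We obtain a partition of $V(G)$ into $W$ parts, with at most $2rbW$ arcs of $H$ between different parts. Each part contains one of the segments, which we take as its *letter*.

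Cut the paths of $\mathcal P$ into maximal subpaths that lie inside one part. There are at most $n+2rbW\le5rnW$ of these. The *word* of a path lists, in order, the letter of each of its subpaths that meets the letter of its part.

There are at least $\xi nW$ pairs of a path and a letter in its word. For at most half of them the letter occurs more than $v$ times. So at least $\xi n/4$ words contain at least $\xi W/4$ letters that each occur at most $v$ times. Apply Proposition 13 to these words, with $i=\lfloor\log v\rfloor$. There are at most $W^m$ sequences of $m$ letters, so $m$ of the words yield the same sequence $Q_1,\dots,Q_m$. Their factors correspond to the required paths $P_1,\dots,P_m$. □

**Theorem 15** *There is a constant $c_0$ such that for every $k\ge2$, every digraph of directed treewidth at least $2^{k^{c_0}}$ contains a $k$-wall. In particular, it has the cylindrical grid of order $k$ as a butterfly minor.*

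**Proof:** Since $\mathrm{dtw}(G)=O(\mathrm{bn}(G))$, we may assume that $n\ge2^{k^C}$. By Lemma 10 we may assume that $\mathcal C$ exists. Let $K$ be as in Theorem 8.

By Proposition 11 and Lemma 4, there are $w,\ell\le(k\log n)^{O(1)}$ such that every relay of width $w$, length $\ell$ and congestion $6\gamma$ contains an $(r+1)K$-fence. Put $s=\lfloor D/(32w^2\ell)\rfloor$. With $c$ as in Lemma 6, put $f=(5K)^c$ and $m=f^{2c}$. Note that $m\le k^{O(1)}$ does not depend on $n$. Let $\xi$, $v$ and the least possible $W$ be as in Lemma 14. Then
$$n/s,\ \ 1/\xi,\ \ v\ \le\ (k\log n)^{O(1)}\qquad\text{and}\qquad\log W=O\big(\log k\cdot\log(k\log n)\big).$$
So if $C$ is large enough, then $s\ge\gamma$, and
$$\xi n\ge4mW^m\qquad\text{and}\qquad s^2\ge4w^3\gamma\,(48r^3nW^3+rn).$$

If $h<48r^3nW^3$, then Lemma 12 gives a relay, and hence an $(r+1)K$-fence in $H$. By Proposition 3, this fence has a return linkage of order $K$.

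Otherwise, apply Lemma 14. Take $P_1,\dots,P_m$ as rails and $Q_1,\dots,Q_m$ as ties. Give the times $1,\dots,f$ to consecutive groups of $m/f$ ties. Lemma 6 applies to the set of all $m^2$ crossings, with $M=f$, and gives a $5K$-fence. This fence lies in the union of at most two rounds, which is balanced and has out-degrees at most 4. By Proposition 3, it has a return linkage of order $K$.

In both cases Theorem 8 yields a $k$-wall. □

## 7 Feedback vertex sets in mixed graphs: packing and covering

As in [1], a cycle in a mixed graph may use both edges and arcs. It must follow its arcs in their direction, and it may not use an edge twice.

**Corollary 16** *For every $k\ge2$, every mixed graph contains $k$ disjoint cycles or has a FVS of size at most $2^{k^{O(1)}}$.*

**Proof:** Let $G$ be a mixed graph without $k$ disjoint cycles. Replace every edge by two opposite arcs, to obtain a digraph $G'$. Every cycle of $G'$ of length at least three gives a cycle of $G$. So $G'$ has no $k$-wall, and the proof of Theorem 15 shows that $b=\mathrm{bn}(G')\le2^{k^{O(1)}}$.

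For a vertex set $U$, let $\nu(U)$ be the largest number of disjoint cycles in $G[U]$. We show by induction that if $\nu=\nu(U)\ge1$, then $G[U]$ has a FVS of size at most $b(2\nu-1)$.

The sets $U'\subseteq U$ that are strongly connected in $G'$ and satisfy $\nu(U')>\nu/2$ pairwise intersect. So a set $Z$ of at most $b$ vertices meets all of them. Every cycle of $G[U]-Z$ lies in a strong component of $G'[U]-Z$. These components $U_i$ satisfy $\nu(U_i)\le\nu/2$ and $\sum_i\nu(U_i)\le\nu$. Adding $Z$ to the sets given by induction for the components with $\nu(U_i)\ge1$ yields the bound. □

*Remark:* The exponential bound comes only from the last step of Lemma 14, where $m$ paths must agree on a sequence of $m$ letters. Proposition 13, which is used only in that lemma, loses a quasi-polynomial factor, and all other steps are polynomial. By Theorem 8, a polynomial Directed Grid Theorem would follow if directed treewidth $p^{O(1)}$ forced a $p$-fence with a return linkage of order $p^{\Omega(1)}$, however the two intersect.
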